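\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Selection by noise for mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the zero-noise limit of stochastically forced mean curvature flow past conical singularities, where the deterministic flow can have several continuations. For smooth closed hypersurfaces of dimension $2\le n\le6$ whose first singularities are conical, the limit exists almost surely. Each singularity is resolved in the outermost or the innermost way, according to the sign of a linear functional of the driving path. For singular initial data we show that the noise can select a flow which is not extremal.
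\end{abstract}
\maketitle

\section{Introduction}

This paper identifies the limit as $\ve\to0$ of hypersurfaces moving with outward normal velocity $-H+\ve\dot\xi$, at times when mean curvature flow is no longer unique. In level set form the equation reads
\begin{equation}\label{eq:spde}
du^\ve=\Big(\Delta u^\ve-\frac{D^2u^\ve Du^\ve\cdot Du^\ve}{|Du^\ve|^2}\Big)dt+\ve|Du^\ve|\circ d\xi_t\quad\text{on }\R^{n+1}.
\end{equation}
Here $\xi$ is a continuous path, and $u^\ve(0,\cdot)$ is the distance to the boundary of a closed domain $K_0$, taken positive inside and negative outside, and truncated at $\pm1$. We write
\[
K^\ve_t=\{u^\ve(t,\cdot)\ge0\},\qquad U^\ve_t=\{u^\ve(t,\cdot)>0\},\qquad \Gamma^\ve_t=K^\ve_t\setminus U^\ve_t .
\]
The sets $K_t:=K^0_t$ and $U_t:=U^0_t$ are the \emph{outer} and the \emph{inner} flow of $K_0$. After a singularity the set $K_t\setminus U_t$ may have interior points, which is called fattening. Stability of viscosity solutions then says only that the limit points of $\Gamma^\ve_t$ lie somewhere in this set. The stochastic selection problem, which goes back to Dirr, Luckhaus and Novaga \cite{DLN} and to Souganidis and Yip \cite{SY}, asks whether $\Gamma^\ve_t$ converges nevertheless, and to which flow.

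We solve this problem for smooth closed hypersurfaces whose singularities at the first singular time $T$ are conical. A singular point is \emph{conical} if one of its tangent flows is a smooth shrinker of multiplicity one that is smoothly asymptotic to a cone with smooth embedded link. Such singularities occur and can cause fattening \cite{IW,Ket,LZ,CDS}. To each singular point $x_i$ we attach a probability measure $\mu_i$ on $[0,T]$, which depends only on the unperturbed flow. We show that, path by path, the resolution of $x_i$ is decided by the sign of
\begin{equation}\label{eq:G}
G_i(\xi)=\int_{[0,T]}\xi_s\,\mu_i(ds).
\end{equation}
The general statement is Theorem \ref{thm:main}. For a Brownian motion $\beta$ it has the following consequences. Sets converge in the Hausdorff distance.

\begin{theorem}\label{thm:one}
Let $2\le n\le6$ and let $K_0$ be a smooth compact domain. Suppose that its flow has exactly one singular point at the first singular time $T$, and that this point is conical. Let $\xi=\beta$. Then there are $\tau_0>0$ and a nondegenerate centered Gaussian variable $G$ such that, almost surely, for all $t\in(T,T+\tau_0]$,
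\[
\lim_{\ve\to0}\Gamma^\ve_t=\begin{cases}\partial K_t&\text{if }G>0,\\ \partial U_t&\text{if }G<0.\end{cases}
\]
\end{theorem}

Thus, if the flow fattens, each of the two extremal flows is selected with probability $\frac12$. No other continuation is selected, however many there are and however stable they may be. With several singular points the choices are made point by point, and they are correlated.

\begin{theorem}\label{thm:many}
Let $2\le n\le6$ and let $K_0$ be a smooth compact domain. Suppose that all singular points at the first singular time $T$ are conical, and call them $x_1,\dots,x_J$. For $\sigma\in\{+,-\}^J$ there is a smooth mean curvature flow $\partial N^\sigma_t$, $T<t\le T+\tau_0$, which near $x_i$ agrees to infinite order in $t-T$ with the outer flow if $\sigma_i=+$, and with the inner flow if $\sigma_i=-$. For $\xi=\beta$, almost surely,
\[
\lim_{\ve\to0}\Gamma^\ve_t=\partial N^\sigma_t\quad\text{for all }t\in(T,T+\tau_0],\qquad\text{where }\sigma_i=\operatorname{sign}G_i(\beta).
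\]
The vector $(G_i(\beta))_i$ is centered Gaussian with covariances
\[
\iint (s\wedge s')\,\mu_i(ds)\mu_j(ds')>0 .
\]
\end{theorem}

Together with \cite{DLN,SY}, these results might suggest that vanishing noise always resolves an isolated singularity in an extremal way. This is false if the singularity is present in the initial datum.

\begin{theorem}\label{thm:cone}
Let $n=1$, $0<\alpha\le10^{-5}$, $W=\{(x,y):|x|\le-\alpha y\}$ and
\[
K_0=\big(\{y\ge0\}\setminus\inte(-W)\big)\cup W .
\]
Let $W_t=\sqrt t\,W_1$ be the flow of the convex wedge $W$, and let $\xi=\beta$. Then, for every $t>0$, locally and in probability,
\[
\lim_{\ve\to0}\Gamma^\ve_t=\{y=0\}\cup\partial W_t\cup\partial(-W_t).
\]
This limit contains the origin, whereas $\partial K_t$ and $\partial U_t$ do not.
\end{theorem}

The form of one barrier lemma (Lemma \ref{lem:smooth}) follows Gassiat and Gess \cite{GG}. They control a stochastic Hamilton--Jacobi equation by one length $L$, the reciprocal of a semiconcavity constant. The noise acts by sup- and inf-convolutions, which add the increment of the path to $L$, and the deterministic part moves $L$ along an ODE. This gives a scalar equation
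\begin{equation}\label{eq:L}
dL=V(L)\,dt+d\xi,
\end{equation}
and hence estimates that do not involve the variation of $\xi$. In \eqref{eq:spde} the noise acts by dilations and erosions. We take for $L$ the distance by which the noisy front is ahead of a deterministic barrier, and again obtain equations of type \eqref{eq:L}. As long as $L>0$ one may take $V=0$, no matter how singular the barrier is. The task is therefore to show that, shortly before $T$, the noisy front lies on one side of the unperturbed one in a whole neighborhood of $x_i$. This follows from a ratio limit theorem for the linearized flow.

The selection problem remains open in other situations. We treat only the first singular time, and only conical singularities. The restriction $n\le6$ enters through the regularity of the extremal flows proved in \cite{CDS}.

\subsection{Literature}
The level set formulation is due to Chen, Giga and Goto \cite{CGG} and to Evans and Spruck \cite{ES}. Its stochastic version belongs to the theory of Lions and Souganidis \cite{LS,Sou}. For recent work on curvature flows with other noises see \cite{XZ,WZ}.

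For ODE, selection by vanishing noise was studied by Bafico and Baldi \cite{BB}. For curvature flows, the results known to us concern particular planar configurations. In \cite{DLN}, two circles are driven by a forcing term until they touch, and the zero-noise limit charges the two extremal evolutions. In \cite{SY} it is shown, among other things, that for two touching discs the limit is the outer flow. Comparison with balls and parallel sets is a basic tool in these works, and monotonicity in the path was proved by Gassiat and Seeger \cite{GS}. We know of no earlier selection result for $n\ge2$, or for a singularity formed by the unforced flow from smooth data.

Nonuniqueness for smooth surfaces was observed numerically by Angenent, Chopp and Ilmanen \cite{ACI}, and proved by Ilmanen and White \cite{IW}; see also \cite{Ket,LZ}. Singularities of mean convex type do not cause fattening \cite{HW}. Conical singularities are described before the singular time by Chodosh and Schulze \cite{CS}, and after it by Chodosh, Daniels-Holgate and Schulze \cite{CDS}. That positive perturbations are governed near a shrinker by a single growing mode is central to the work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} and of Sun and Xue \cite{SX} on generic flows. Proposition \ref{prop:ratio} is a pointwise statement in this spirit, valid for perturbations that change sign.

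\subsection{Organization of the paper}
Section \ref{sec:main} contains the assumptions and the path-by-path theorem. Theorems \ref{thm:one} and \ref{thm:many} are deduced from it in Section \ref{sec:app}. It is proved in Section \ref{sec:proof}, except for the construction of the flows $N^\sigma$, which is deferred to Section \ref{sec:glue}. Theorem \ref{thm:cone} is proved in Section \ref{sec:opt}. Appendix \ref{sec:visc} collects the facts on level set solutions that we use.

\subsection{Notation}
Paths start at $0$, and $\xi_{s,t}=\xi_t-\xi_s$. For a closed set $E$, $d_E$ is the signed distance to $\partial E$, negative inside, and $E^{[\ell]}=\{d_E\le\ell\}$. The outer normal, mean curvature and second fundamental form of $\partial E$ are $\nn$, $H$ and $A$, with $H>0$ for balls. The \emph{defect} of a smooth moving domain is its outward normal velocity plus $H$.

A family of smooth domains is \emph{tame} if the boundary at time $t$ has reach at least $c|t-T|^{1/2}$, and $|\nabla^jA|\le C_j|t-T|^{-(j+1)/2}$ for all $j\ge0$. Two families \emph{agree to infinite order} on a set if their signed distance functions, truncated at some fixed small height, differ there by $O((t-T)^k)$ for every $k$.

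On a mean curvature flow, $\partial_t$ is the derivative along normal trajectories, and $\cL=\partial_t-\Delta-|A|^2$. Constants $c,C>0$ may change from line to line and never depend on $\ve$.

\section{Main abstract result}\label{sec:main}

Let $K_0$ be a smooth compact domain, and let $M_t=\partial K_t$, $0\le t<T$, be its classical flow up to the first singular time.

\begin{assumption}\label{asn:before}
There are points $x_1,\dots,x_J$ with the following properties.
\begin{enumerate}
\item Away from these points, $M_t$ converges as $t\uparrow T$ to an embedded hypersurface, smoothly and with multiplicity one.
\item For each $i$, the flows $\lambda^{-1}(M_{T+\lambda^2t}-x_i)$ converge as $\lambda\to0$ to the flow $\sqrt{-t}\,\Sigma_i$ of a connected, nonflat, embedded shrinker. The convergence is smooth and of multiplicity one on compact subsets of $\big((-\infty,0]\times\R^{n+1}\big)\setminus\{(0,0)\}$.
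\end{enumerate}
\end{assumption}

By scaling, $(K_t)_{t<T}$ is then tame, and
\begin{equation}\label{eq:A}
|A|^2(t,x)\le C_0\max_i\big(|x-x_i|^2+T-t\big)^{-1}.
\end{equation}
Comparison with shrinking balls shows that $K_T$ is the domain bounded by $M_T=\lim_{t\uparrow T}M_t$, and that $U_T=\inte K_T$.

\begin{assumption}\label{asn:after}
Let $E$ be a compact domain that coincides with $K_T$ near one of the points $x_i$ and is smooth elsewhere. Then, for a short time, the outer and the inner flow of $E$, started at time $T$, are tame smooth domains moving by mean curvature. Away from $x_i$ they are smooth up to time $T$.
\end{assumption}

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{asn:before} and \ref{asn:after} hold. Then there are probability measures $\mu_1,\dots,\mu_J$ on $[0,T]$ with no atom at $0$, a number $\tau_0>0$, and tame mean curvature flows $(N^\sigma_t)_{T<t\le T+\tau_0}$, $\sigma\in\{+,-\}^J$, with the following properties.
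\begin{enumerate}
\item Let $\xi$ be a continuous path with $G_i(\xi)\ne0$ for all $i$, and let $\sigma_i=\operatorname{sign}G_i(\xi)$. For every $\eta>0$ and all sufficiently small $\ve$,
\begin{equation}\label{eq:conv}
(N^\sigma_t)^{[-\eta]}\subset U^\ve_t\subset K^\ve_t\subset (N^\sigma_t)^{[\eta]},\qquad T+\eta\le t\le T+\tau_0 .
\end{equation}
\item $N^{(+,\dots,+)}_t=K_t$ and $\inte N^{(-,\dots,-)}_t=U_t$. If $\sigma_i=\sigma_i'$, then $N^\sigma$ and $N^{\sigma'}$ agree to infinite order near $x_i$.
\end{enumerate}
\end{theorem}

In particular, the values of $\xi$ after time $T$ have no influence on the limit.

\section{Applications}\label{sec:app}

We verify the assumptions by means of two published results.

By \cite{CS}, the tangent flow at a conical singular point is unique, the point is isolated among the singular points at time $T$, and $M_T$ is smoothly modeled there on the asymptotic cone of the shrinker.

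Next, let $2\le n\le6$, and consider a compact hypersurface that is smooth except at one point, where it is modeled on a cone with smooth embedded link. By \cite{CDS}, its two extremal flows are smooth for a short time. Their parabolic blow-ups at that point converge, smoothly and with multiplicity one, to the two extremal expanding flows of the cone.

\begin{proposition}\label{prop:verify}
If $2\le n\le6$ and all singular points at time $T$ are conical, then Assumptions \ref{asn:before} and \ref{asn:after} hold.
\end{proposition}

\begin{proof}
The singular set at time $T$ is compact, hence finite by \cite{CS}. The convergence to the tangent flow is smooth away from $(0,0)$, and $\Sigma_i$ is not flat, by the local regularity theorem \cite{Wh}. The shrinker is connected because any two properly embedded shrinkers intersect (cf.\ \cite{CCMS}).

For Assumption \ref{asn:after}, the smoothness for $t>T$ is the result of \cite{CDS}, and the convergence of the blow-ups gives the tame bounds in $\{|x-x_i|\le R\sqrt{t-T}\}$ for every fixed $R$. At any other point $x$, the initial hypersurface is uniformly smooth at scale $|x-x_i|\wedge1$. For $R$ large, pseudolocality \cite{INS} and the interior estimates of \cite{EH} therefore give the tame bounds there, as well as smoothness up to time $T$.
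\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:many}]
The variables $G_i(\beta)$ are jointly Gaussian with the stated covariances, which are positive since $\mu_i(\{0\})=0$. Hence $G_i(\beta)\ne0$ almost surely, and Theorem \ref{thm:main} applies. The inclusions \eqref{eq:conv} imply $\Gamma^\ve_t\to\partial N^\sigma_t$.
\end{proof}

\begin{remark}
The same proof applies to fractional Brownian motion with any Hurst parameter. For $J=2$ and Brownian noise, the two signs differ with probability $\frac1\pi\arccos\varrho$, where $\varrho$ is the correlation of $G_1$ and $G_2$. This probability is less than $\frac12$, and it vanishes only if $\mu_1=\mu_2$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Section \ref{sec:par} provides the scalar equations. In Section \ref{sec:lin} they are used to linearize \eqref{eq:spde} until shortly before $T$, and in Section \ref{sec:cross} to pass the singular time.

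We state one-sided results only. The opposite ones follow by replacing $(u,\xi)$ with $(-u,-\xi)$, which exchanges each domain with its complement.

\subsection{Parallel sets}\label{sec:par}
In this subsection $u$ is a solution to \eqref{eq:spde} with $\ve=1$, and $\gamma\in\R$. Subflows are defined in Appendix \ref{sec:visc}. The first lemma requires no regularity of the barrier.

\begin{lemma}\label{lem:gap}
Let $\zeta\in C^1([a,b])$, and let $L:[a,b]\to(0,\infty)$ satisfy
\[
dL=d\xi-d\zeta .
\]
Let $O$ be an open ball or $\R^{n+1}$, and let $Z$ be a $\zeta$-subflow in $(a,b)\times O'$, where $O'$ is an open neighborhood of $\{\dist(\cdot,O)\le\max L\}$. Set $Z^L=\{(t,x):\dist(x,Z_t)\le L(t)\}$.
\begin{enumerate}
\item If $\xi\in C^1$, then $Z^L$ is a $\xi$-subflow in $(a,b)\times O$.
\item If $u\ge\gamma$ on the part of $Z^L$ in the parabolic boundary of $(a,b)\times O$, then $u\ge\gamma$ on $Z^L\cap([a,b)\times O)$.
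\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\varphi|_{Z^L}$ has a local minimum at $(t_0,x_0)$. Write $x_0=y_0+L(t_0)e$ with $y_0\in Z_{t_0}$ and $|e|\le1$. The restriction to $Z$ of $(t,y)\mapsto\varphi(t,y+L(t)e)$ has a local minimum at $(t_0,y_0)$. Hence, at $(t_0,x_0)$,
\[
\partial_t\varphi+\dot L\,e\cdot D\varphi\le F^*(D\varphi,D^2\varphi)+\dot\zeta|D\varphi| .
\]
The point $x_0$ is also a local minimum of $\varphi(t_0,\cdot)$ on the closed ball of radius $L(t_0)$ about $y_0$. Thus $e\cdot D\varphi=-|D\varphi|$, and the claim follows from $\dot\zeta+\dot L=\dot\xi$.

(2) For $\xi\in C^1$ this follows from (1) and comparison. In general, approximate $\xi$ uniformly by $C^1$ paths, keeping $L(a)$ fixed. The corresponding radii and solutions converge uniformly, by \eqref{eq:stab}. The boundary condition therefore holds with $\gamma-o(1)$, and we pass to the limit.
\end{proof}

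For smooth barriers, $L$ may have either sign.

\begin{lemma}\label{lem:smooth}
Let $(\Omega_t)_{a\le t\le b}$ be closed domains with compact boundaries, smooth in space and $C^1$ in time. Let $V(t,\ell)$ be continuous, and Lipschitz in $\ell$. Let $L$ solve
\[
dL=V(t,L)\,dt+d\xi\quad\text{on }[a,b].
\]
Suppose that, for all $(t,\ell)$ near the graph of $L$, the reach of $\partial\Omega_t$ exceeds $|\ell|$, and the defect of $s\mapsto\Omega_s^{[\ell]}$ at time $t$ is at most $-V(t,\ell)$. If $u(a,\cdot)\ge\gamma$ on $\Omega_a^{[L(a)]}$, then $u(t,\cdot)\ge\gamma$ on $\Omega_t^{[L(t)]}$ for all $t\in[a,b]$.
\end{lemma}

\begin{proof}
For $\xi\in C^1$, the defect of $t\mapsto\Omega_t^{[L(t)]}$ is at most $-V+\dot L=\dot\xi$. This family is thus a $\xi$-subflow, and comparison applies. Both $L$ and $u$ depend continuously on $\xi$ in the uniform norm, which gives the general case.
\end{proof}

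We shall also use the following formula. If $\Omega_t$ moves by mean curvature and $|\ell|$ is at most half the reach, then the defect of $\Omega_t^{[\ell]}$ is
\begin{equation}\label{eq:par}
-\ell\sum_j\frac{\kappa_j^2}{1+\ell\kappa_j}\le2|\ell||A|^2,
\end{equation}
where the $\kappa_j$ are the principal curvatures of $\partial\Omega_t$.

\subsection{The linearized equation}\label{sec:lin}
Define $w$, $v$ and $\phi_s$ on $(M_t)_{t<T}$ by
\begin{gather*}
\cL w=|A|^2\xi_t,\quad w(0,\cdot)=0,\qquad v=w+\xi,\\
\cL\phi_s=0\ \text{ for }t>s,\quad\phi_s(s,\cdot)=1 .
\end{gather*}
Let $\phi=\phi_0$. By the maximum principle,
\begin{equation}\label{eq:phi}
1\le\phi_s\le\phi\le\phi_s\max_{M_s}\phi(s,\cdot),\qquad\phi\le C(T-t)^{-C_0}.
\end{equation}

\begin{proposition}\label{prop:ratio}
For each $i$ there is a probability measure $\mu_i$ on $[0,T]$, with $\mu_i(\{0\})=0$, such that for every continuous path $\xi$
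\[
\frac{v(t,x)}{\phi(t,x)}\to\int\xi\,d\mu_i\qquad\text{as }(t,x)\to(T,x_i),\ t<T,\ x\in M_t .
\]
\end{proposition}

\begin{proof}
Assume $x_i=0$. Let $P_r=\{(t,x):T-r^2\le t<T,\ x\in M_t,\ |x|\le r\}$, and let $\partial P_r$ be its parabolic boundary. Fix $r_0$ such that the balls $B_{4r_0}(x_j)$ are disjoint.

\emph{Step 1: a supersolution.} Set $m=4JC_0$, $\Lambda=8(m+1)$ and
\[
\rho_j^2=|x-x_j|^2+\Lambda(T-t),\qquad\Psi=\sum_j\rho_j^{-2m}.
\]
We have $(\partial_t-\Delta)\rho_j^2=-2n-\Lambda$ and $|\nabla\rho_j^2|^2\le4\rho_j^2$. Hence $(\partial_t-\Delta)\rho_j^{-2m}\ge\frac12m\Lambda\rho_j^{-2m-2}$. Since $|A|^2\le C_0\Lambda\max_j\rho_j^{-2}$ by \eqref{eq:A}, we obtain $\cL\Psi\ge|A|^2\Psi$. It follows that $\phi\le C\Psi$, so $\phi$ is bounded on $\{|x|=r_0\}$.

For $r>0$ we also have $\cL(1+r^{2m}\Psi)\ge|A|^2(r^{2m}\Psi-1)$. The right-hand side is negative only where all $\rho_j>r$, and there $|A|^2\le C_0\Lambda r^{-2}$. Therefore
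\begin{equation}\label{eq:super}
\cL\Big(e^{C_0\Lambda(t-T+r^2)/r^2}(1+r^{2m}\Psi)\Big)\ge0 .
\end{equation}

\emph{Step 2: good scales.} Let $\Phi(t)$ be the maximum of $\phi(t,\cdot)$ over $M_t\cap\overline B_{r_0}$. Since $\cL H=0$, we have $\phi\ge c|H|$. A smooth minimal shrinker is flat, so $H\not\equiv0$ on $\Sigma_i$, and
\[
\Phi(t)\ge c\,(T-t)^{-1/2}\qquad\text{for $t$ near $T$}.
\]
In particular, for such $t$ the maximum is attained inside the ball.

Suppose that, for all $t$ near $T$, every maximum point satisfied $|x|^2\ge4C_0(T-t)$. Then \eqref{eq:A} would give $\Phi'\le\Phi/(4(T-t))$ almost everywhere, which contradicts the lower bound. Hence there are times $t_k=T-r_k^2\uparrow T$ and points $y_k\in M_{t_k}$ with
\[
|y_k|\le2\sqrt{C_0}\,r_k,\qquad\phi(t_k,y_k)=\Phi(t_k).
\]
For large $k$ we have $\phi\le\Phi(t_k)$ on the parabolic boundary of $(t_k,T)\times B_{r_0}$. Comparison with \eqref{eq:super} for $r=r_k$ yields
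\begin{equation}\label{eq:upper}
\phi\le C\phi(t_k,y_k)\quad\text{on }\partial P_{r_k/2}.
\end{equation}

\emph{Step 3: decay of the oscillation.} We claim that there are $R,c>0$ such that, for large $k$, every nonnegative solution to $\cL f=0$ in $P_{Rr_k}$ satisfies
\begin{equation}\label{eq:harnack}
f\ge c\,f(t_k,y_k)\quad\text{on }\partial P_{r_k/2}.
\end{equation}
Indeed, after rescaling by $r_k$ the flows converge smoothly away from $(0,0)$. The points $(t_k,y_k)$ become points in a fixed compact set at time $-1$. The sets $\partial P_{r_k/2}$ lie in a fixed compact subset of $\{-\frac14\le t\le0\}\setminus\{(0,0)\}$. Since $\Sigma_i$ is connected, any two such points of the limit flow can be joined by a curve in the flow that is parametrized by time and avoids $(0,0)$. By compactness, we get chains of boundedly many parabolic cylinders on which $\cL$ is uniformly parabolic with bounded coefficients. The Harnack inequality \cite{Li} gives \eqref{eq:harnack}.

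Fix $s<T$, and let $\theta=\phi_s/\phi$ and $\omega(r)=\osc_{P_r}\theta$. The functions
\[
\big(\theta-\inf_{P_{Rr_k}}\theta\big)\phi\qquad\text{and}\qquad\big(\sup_{P_{Rr_k}}\theta-\theta\big)\phi
\]
are nonnegative solutions in $P_{Rr_k}$, with sum $\omega(Rr_k)\phi$. For one of them, call it $f$, we have $f/\phi\ge\frac12\omega(Rr_k)$ at $(t_k,y_k)$. By \eqref{eq:upper} and \eqref{eq:harnack}, $f/\phi\ge c\,\omega(Rr_k)$ on $\partial P_{r_k/2}$. The quotient $f/\phi$ solves a parabolic equation with no term of order zero, so the same bound holds in $P_{r_k/2}$. Thus
\[
\omega(r_k/2)\le(1-c)\,\omega(Rr_k).
\]
Since $\omega$ is monotone and bounded, $\omega(0+)=0$. Hence $\phi_s/\phi$ has a limit at $(T,0)$.

\emph{Step 4: the measure.} Let $p_s\ge0$ solve $\cL p_s=0$ for $t>s$, with $p_s(s,\cdot)=|A|^2(s,\cdot)$. By Duhamel's formula, $w=\int_0^t\xi_sp_s\,ds$ and $\phi_s=1+\int_s^tp_{s'}\,ds'$. Consequently
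\[
\frac v\phi(t,x)=\int\xi\,d\mu_{t,x},\qquad\mu_{t,x}=\frac{\delta_t+1_{[0,t]}(s)\,p_s(t,x)\,ds}{\phi(t,x)} .
\]
This is a probability measure, and $\mu_{t,x}([s,T])=\phi_s/\phi$ for $s\le t$. By Step 3, $\mu_{t,x}$ converges weakly to a probability measure $\mu_i$. By \eqref{eq:phi}, $\mu_i([s,T])\ge1/\max\phi(s,\cdot)$, which tends to $1$ as $s\to0$.
\end{proof}

The function $\ve v$ describes the noisy front up to a time that is polynomially close to $T$.

\begin{proposition}\label{prop:lin}
There is $q>0$ such that, with $h=\ve^{1/(2q)}$ and $\ve$ small, $U^\ve_{T-h}$ contains the domain bounded by the normal graph over $M_{T-h}$ of a function $\ve v(T-h,\cdot)+o(\ve)$. The error is uniform on $M_{T-h}$.
\end{proposition}

\begin{proof}
We have $|w|\le\|\xi\|_\infty\phi$. By \eqref{eq:phi}, tameness and interior estimates at scale $\sqrt{T-t}$, the functions $w$, $\nabla w$, $\nabla^2w$ and $\partial_tw$ are bounded by a power of $(T-t)^{-1}$.

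Let $\Omega_t$ be the domain bounded by the normal graph of $\ve w$ over $M_t$, and let $|\ell|\le\ve(\|\xi\|_\infty+1)$. Up to quadratic errors, the normal velocity of $\Omega_t^{[\ell]}$ is $-H+\ve\partial_tw$, and its mean curvature is $H-\ve\Delta w-|A|^2(\ve w+\ell)$. Hence there is an exponent $p$ such that, as long as $\ve(T-t)^{-p}$ is small, the reach of $\partial\Omega_t$ exceeds $|\ell|$ and the defect of $\Omega^{[\ell]}_t$ equals
\[
|A|^2(\ve\xi_t-\ell)+O\big(\ve^2(T-t)^{-p}\big).
\]
We take $p$ so large that it also covers the bounds on $w$. Lemma \ref{lem:smooth} applies to the equation
\[
dL=-\Big(\frac{C_0|L-\ve\xi_t|}{T-t}+\frac{C\ve^2}{(T-t)^p}\Big)dt+\ve\,d\xi,\qquad L(0)=-\ve^2 .
\]
Its solution is $L=\ve\xi-e$, where $0<e\le C\ve^2(T-t)^{-q}$ with $q=p+C_0$. On $[0,T-h]$ we thus have $e\le C\ve^{3/2}$ and $\ve(T-t)^{-p}\le C\ve^{1/2}$, so the conditions above are met.

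Since $u^\ve(0,\cdot)\ge\ve^2$ on $\Omega_0^{[L(0)]}$, the lemma gives $\Omega_t^{[L(t)]}\subset U^\ve_t$. The boundary of this domain is a normal graph over $M_t$ of height $\ve w+L+O(\ve^{3/2})=\ve v+O(\ve^{3/2})$.
\end{proof}

\subsection{Passing the singular time}\label{sec:cross}
For each $i$, choose compact domains
\[
E^{i,-}\subset K_T\subset E^{i,+}
\]
that coincide with $K_T$ outside $\bigcup_{j\ne i}B_{r_0}(x_j)$ and are smooth except at $x_i$. To obtain them, add a generic small multiple of a cutoff function to a defining function of $K_T$, and use Sard's theorem.

For $t>T$, let $E^{i,+}_t$ be the outer flow of $E^{i,+}$, and let $E^{i,-}_t$ be the closure of the inner flow of $E^{i,-}$. Assumption \ref{asn:after} applies to them, and by comparison
\begin{equation}\label{eq:sandwich}
\inte E^{i,-}_t\subset U_t\subset K_t\subset E^{i,+}_t .
\end{equation}

\begin{proposition}\label{prop:cross}
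Suppose that $G_i(\xi)>0$. Then there is $r>0$ with the following property. For every $k$, every $t>T$ sufficiently close to $T$, and all sufficiently small $\ve$,
\[
(E^{i,+}_t)^{[-(t-T)^k]}\cap B_r(x_i)\subset U^\ve_t .
\]
\end{proposition}

\begin{proof}
Assume $x_i=0$, and let $c_0=G_i(\xi)/4$. By Proposition \ref{prop:ratio} and $\phi\ge1$, there is $r\le r_0/5$ such that $v\ge3c_0$ on $M_t\cap B_{5r}$ for $t$ near $T$. With $h$ as in Proposition \ref{prop:lin} and $\ve$ small, this gives
\begin{equation}\label{eq:ahead}
K_{T-h}^{[2c_0\ve]}\cap B_{4r}\subset U^\ve_{T-h}.
\end{equation}

Let $N_t=K_t$ for $t\le T$ and $N_t=E^{i,+}_t$ for $t>T$, and let $d=d_{N_t}$. In $B_{r_0}$, $N$ is a $0$-subflow. At $t=T$ this holds because $N$ contains the subflow $K$ and has the same slice there. Away from the origin, $\partial N_t$ is smooth across $t=T$.

\emph{Step 1: a deterministic barrier.} Take a smooth $\chi:\R^{n+1}\to[0,1]$ with $\chi=0$ on $B_r$, $\chi=1$ outside $B_{3r/2}$, and $|D\chi|^2\le C\chi$. We choose, in this order, a large $k>2q$, a small $\delta$, a large $\Lambda$ and a small $\tau$, all independent of $\ve$. For $T-h\le t\le T+\tau$ set
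\[
\vartheta=\chi(x)+\Lambda(t-T+2h),\qquad g=\delta(3\Lambda h)^k-\delta\vartheta^k,
\]
and $Z_t=\{d\le g\}\cap\overline B_{4r}$. For $\tau$ and $\ve$ small we have $\Lambda h\le\vartheta\le2$. We claim that $Z$ is a $0$-subflow in $B_{3r}$.

In $B_r$, $g$ depends only on $t$ and is decreasing. For $t<T+h$ it is positive, and the claim follows from Lemma \ref{lem:gap}(1) with $\zeta=0$ and $\xi=L=g$. For $t\ge T+h$ we have
\[
|g|\le\delta\vartheta^k\le\delta(3\Lambda(t-T))^k,
\]
which is less than half the reach of $\partial N_t$ if $\tau$ is small. By \eqref{eq:par} and tameness, the defect of $Z$ is at most
\[
\dot g+\frac{C|g|}{t-T}\le\Big(C-\frac k3\Big)\frac{\delta\vartheta^k}{t-T}.
\]
Here $C$ depends only on $E^{i,+}$, so the defect is negative for large $k$.

In $B_{3r}\setminus\overline B_{r/2}$, and for $|t-T|$ and $|d|$ small, $d$ is smooth and satisfies $|\partial_td-\Delta d|\le C|d|$ and $D^2d\,Dd=0$. Choose $\delta$ so small that $\partial Z_t$ lies in this region and $|Dg|\le\frac12$. The defect of $Z$, multiplied by $|Dd-Dg|$, is then at most
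\[
\partial_tg+C\big(|g|+|Dg|+|D^2g|\big)\le\delta\vartheta^{k-1}\big(-k\Lambda+C3^k+Ck^2\big).
\]
This is negative for large $\Lambda$, and the claim is proved.

\emph{Step 2: the gap.} Decrease $\tau$ so that $\xi$ oscillates by less than $c_0$ on $[T-\tau,T+\tau]$. Then
\[
L(t)=\ve\,(c_0+\xi_{T-h,t})\in(0,2c_0\ve),\qquad T-h\le t\le T+\tau .
\]
We apply Lemma \ref{lem:gap}(2) with $\zeta=0$, $O=B_{2r}$ and the path $\ve\xi$.

At time $T-h$, the points of $Z^L$ satisfy $d\le\delta(3\Lambda h)^k+c_0\ve$. This is at most $2c_0\ve$ for small $\ve$, because $k>2q$. By \eqref{eq:ahead}, $u^\ve>0$ at these points.

On the lateral boundary, the points of $Z^L$ satisfy $d\le-\delta/2$ for small $\ve$. Since $U_T=\inte K_T$, the function $u^0$ has a positive lower bound on $\{|x|=2r,\ d\le-\delta/2,\ |t-T|\le\tau\}$ if $\tau$ is small. By \eqref{eq:stab}, so does $u^\ve$.

By compactness, $u^\ve\ge\gamma$ on the relevant part of the parabolic boundary for some $\gamma>0$. The lemma gives $Z_t\cap B_{2r}\subset U^\ve_t$ for $t<T+\tau$. If $t>T$ is fixed and $h\le t-T$, then $g\ge-\delta(3\Lambda(t-T))^k$ in $B_r$. Since $k$ can be taken arbitrarily large, the proposition follows.
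\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mu_i$ be given by Proposition \ref{prop:ratio}, and $N^\sigma$ by Proposition \ref{prop:glue} below. Fix $\xi$ and $\sigma$ as in (1). We first show that for every $k$, every sufficiently small $s>0$ and all sufficiently small $\ve$,
\begin{equation}\label{eq:pinch}
(N^\sigma_{T+s})^{[-s^k]}\subset U^\ve_{T+s}\subset K^\ve_{T+s}\subset\inte(N^\sigma_{T+s})^{[s^k]}.
\end{equation}

By \eqref{eq:stab} and \eqref{eq:sandwich}, as $\ve\to0$ the set $U^\ve_t$ eventually contains any compact subset of $\inte E^{i,-}_t$, and $K^\ve_t$ eventually lies in any neighborhood of $E^{i,+}_t$. By Proposition \ref{prop:glue}, this proves \eqref{eq:pinch} outside arbitrarily small fixed balls about the points $x_i$. Near a point with $\sigma_i=+$ it also proves the last inclusion, and the first one is Proposition \ref{prop:cross}. The points with $\sigma_i=-$ are symmetric.

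Now apply Lemma \ref{lem:smooth} to $\Omega_t=N^\sigma_t$ on $[T+s,T+\tau_0]$. By \eqref{eq:par} and tameness, we may use
\[
dL=-\frac{C_1|L|}{t-T}\,dt+\ve\,d\xi,\qquad L(T+s)=-s^k,
\]
with a constant $C_1\ge1$ depending only on $N^\sigma$. Take $k>C_1$. As $\ve\to0$, $L$ converges uniformly to $-s^{k-C_1}(t-T)^{C_1}$. For small $s$, this is less in absolute value than both $\eta$ and half the reach. The first inclusion in \eqref{eq:conv} follows, and the last one is symmetric.

For (2), take $\xi_t=t$, so that all $G_i(\xi)>0$. Then $u^\ve\ge u^0$ by comparison, and $u^\ve\to u^0$. Thus $K^\ve_t\supset K_t$ and $K^\ve_t\to K_t$, and (1) gives $K_t=N^{(+,\dots,+)}_t$. The path $\xi_t=-t$ identifies the inner flow in the same way. The last assertion is part of Proposition \ref{prop:glue}.\qed

\section{Construction of the limit flows}\label{sec:glue}

If $J=1$, one can take $N^\pm=E^{1,\pm}$. In general the flows have to be glued.

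\begin{proposition}\label{prop:glue}
For each $\sigma$ there is a tame mean curvature flow $(N^\sigma_t)_{T<t\le T+\tau_0}$ that agrees to infinite order
\begin{enumerate}
\item with $E^{i,\sigma_i}$ on $B_{2r_0}(x_i)$;
\item with both $E^{i,+}$ and $E^{i,-}$ on $B_{2r_0}(x_i)\setminus B_r(x_i)$, for every $r>0$;
\item with both $E^{1,+}$ and $E^{1,-}$ outside $\bigcup_iB_{2r_0}(x_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that two flows are smooth up to time $T$ in an open set, and coincide there at time $T$. They are then normal graphs of two functions that solve the same equation with the same initial values, so all time derivatives of these functions agree at time $T$. Hence the flows agree to infinite order, together with all derivatives, on compact subsets.

Let $\tilde N_t$ equal $E^{i,\sigma_i}_t$ in $B_{2r_0}(x_i)$ and $E^{1,+}_t$ outside $\bigcup_iB_{3r_0}(x_i)$. In the annuli between, interpolate the graph functions with a cutoff. The family $\tilde N$ is tame and has properties (1)--(3). Its defect $e$ is supported in the annuli and vanishes to infinite order at $t=T$, with all derivatives.

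For small $s>0$, take a smooth cutoff $\chi_s(t)\in[0,1]$ equal to $1$ for $t\le T+s$ and to $0$ for $t\ge T+2s$. We look for a normal graph $f$ over $\partial\tilde N_t$ that has defect $\chi_se$, with $f=0$ for $t\le T+s$. Fix a small $\eta_0>0$. As long as
\begin{equation}\label{eq:small}
(t-T)^{-1/2}|f|+|\nabla f|\le\eta_0,
\end{equation}
this is a uniformly parabolic quasilinear equation, whose coefficients are uniformly smooth at scale $\sqrt{t-T}$.

At a maximum of $|f|$, comparison with the parallel hypersurface gives
\[
\partial_t|f|\le C|f|/(t-T)+|e| .
\]
Hence $|f|\le C_k(t-T)^k$ for all $k$, uniformly in $s$. Interior estimates \cite{Li} and interpolation give the same decay for all spatial derivatives of $f$. Therefore \eqref{eq:small} holds strictly, and the solution exists, up to a time $T+\tau_0$ that does not depend on $s$. A subsequential limit as $s\to0$ is the required flow.
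\end{proof}

\section{Optimality}\label{sec:opt}

We now prove Theorem \ref{thm:cone}, which shows that Theorem \ref{thm:one} does not extend to conical initial data. The mechanism is different here. The noise acts at all scales near $t=0$, and a much smaller fluctuation is needed to detach the thin wedge than to reattach it.

Write $z=(x,y)$, and set
\[
S=\{y>-\tfrac12\}\cup\big(W-2e_2+B_1\big),\qquad\lambda(t)=\sqrt{t+t_0},\qquad t_0=820^2-1 .
\]
The two parts of $S$ are convex and are at distance $\frac12$ from each other.

\begin{lemma}\label{lem:cut}
Let $u$ solve \eqref{eq:spde} with $\ve=1$ on $[0,b]$, where $b>1$,
\[
|\xi_t|\le\tfrac15\sqrt{t\vee1}\qquad\text{and}\qquad\xi_1=-\tfrac1{10}.
\]
Suppose that $u(0,z)\le-\gamma$ whenever $\dist(z,\{y\ge0\}\cup W)\ge\frac1{40}$. Then $u(t,\cdot)\le-\gamma$ outside $\lambda(t)S$ for $1\le t<b$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:smooth} to $-u$ and to any disc of radius $40$ whose center has distance at least $40+\frac1{40}$ from $\{y\ge0\}\cup W$. The radius $\rho$ of the barrier solves
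\[
d\rho=-\frac{dt}\rho-d\xi,\qquad\rho(0)=40 .
\]
Thus $\rho\ge20$ on $[0,1]$, and $\rho(1)\ge40+\frac1{20}$.

Let $\nn_\pm=(\pm1,\alpha)/\sqrt{1+\alpha^2}$ be the normals of $W$. If $y\le-81$ and $z\cdot\nn_\pm\ge-\frac1{40}$ for one of the two signs, then $z+(40+\frac1{20})\nn_\pm$ is an admissible center, and so $u(1,z)\le-\gamma$. Since $1/(40\alpha)\ge1640$, it follows that
\begin{equation}\label{eq:cut}
\{u(1,\cdot)>-\gamma\}\subset\{y>-81\}\cup(W-1640\,e_2).
\end{equation}

Let $\nn$ and $\kappa$ be the outer normal and the curvature of $\partial S$. The defect of $\lambda(t)S$ is $(z\cdot\nn+2\kappa)/(2\lambda)$, where $z\in\partial S$. The numerator equals $\frac12$ on the line, is at least $1$ on the circular arc, and is at least $1-2\alpha$ on the two rays. Hence the complement $Z$ of $\lambda(t)S$ is a $\zeta$-subflow for $\zeta=-\frac25\lambda$. At the two points where the arc meets the rays, $\partial S$ is $C^{1,1}$ and convex, and the inequality for the rays applies.

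We use Lemma \ref{lem:gap}(2) for $-u$ on $[1,b]$, with
\[
L=\tfrac25\lambda-\xi>0 .
\]
We have $L(1)=328.1$, while the right-hand side of \eqref{eq:cut} has distance at least $329$ from $Z_1$. The initial condition is therefore satisfied, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Fix $t>0$. The problem is invariant under $(z,u,\beta)\mapsto(-z,-u,-\beta)$. It therefore suffices to show that $\mathbb P(u^\ve(t,\cdot)<0\text{ on }Q)\to1$ for compact sets $Q$ contained in $\inte(-W_t)$ or in $\{y<0\}\setminus W_t$. In the first case $u^0(t,\cdot)<0$ on $Q$, by comparison with upward translates of $-W_t$, and \eqref{eq:stab} applies. We consider the second case.

\emph{Step 1: the last large fluctuation.} The process $Y_\theta=e^{\theta/2}\beta(e^{-\theta})$, $\theta\ge0$, is a stationary Ornstein--Uhlenbeck process with scale function $\int_0^ye^{r^2/2}dr$. Let $\theta_*$ be the first time at which $Y=-1/(10\ve)$, and set $s=e^{-\theta_*}$. Then $s>0$, and $s\to0$ almost surely as $\ve\to0$. By the form of the scale function, with probability tending to one $|Y|\le1/(5\ve)$ on $[0,\theta_*]$.

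By the strong Markov property of $Y$, the process $(\beta_{sr}/\sqrt s)_{0\le r\le1}$ is a Brownian bridge from $0$ to $-1/(10\ve)$. Hence, with probability tending to one, the path $r\mapsto\ve\beta_{sr}/\sqrt s$ satisfies the hypotheses of Lemma \ref{lem:cut} with $b=1/s$.

Since $K_0$ is a cone contained in $\{y\ge0\}\cup W$, the lemma applies to $u^\ve(sr,\sqrt s\,z)$. Fix a small $\delta>0$. With probability tending to one, there is $\gamma>0$ such that
\[
u^\ve(\delta,\cdot)\le-\gamma\quad\text{outside }\lambda_*S,\qquad\text{where }\lambda_*=\sqrt{\delta+st_0}\in[\sqrt\delta,\sqrt{2\delta}].
\]

\emph{Step 2: after time $\delta$.} Enlarge the two parts of $\lambda_*S$ by $\lambda_*/8$, and let each evolve by its deterministic inner flow from time $\delta$. The half-plane is stationary and the other convex set shrinks, so they stay at a positive distance from each other. The complement $Z$ of their union is therefore a $0$-subflow.

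With probability tending to one, $L(r)=\lambda_*/8-\ve\beta_{\delta,r}$ is positive on $[\delta,t+1]$. Lemma \ref{lem:gap}(2) then gives $u^\ve(t,\cdot)<0$ on $Z_t$. By comparison with a translate of $W$, the complement of $Z_t$ is contained in
\[
\{y>-\sqrt\delta\}\cup\big(W_{t-\delta}+C\sqrt\delta\,e_2\big),
\]
where $C$ depends only on $\alpha$. For small $\delta$ this set does not meet $Q$. This proves the convergence.

Finally, $\inte K_0$ and $\R^2\setminus K_0$ each consist of three disjoint convex sectors of opening less than $\pi$. For $\gamma>0$, each of the sets $\{\pm u^0(0,\cdot)>\gamma\}$ consists of three translates of such sectors, at positive distance from each other. As in Step 2, these evolve separately, and each stays inside the flow of its sector. The flow of a sector omits a neighborhood of the origin at time $t$. Hence $u^0(t,\cdot)=0$ near the origin, so $0\notin\partial K_t\cup\partial U_t$.
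\end{proof}

\appendix
\section{Stochastic viscosity solutions}\label{sec:visc}

Let $F(p,X)=\operatorname{tr}X-Xp\cdot p/|p|^2$, and let $F^*$ be its upper semicontinuous envelope. Let $\xi\in C^1$, and let $u_0$ be bounded and Lipschitz. Then the equation
\[
\partial_tu=F(Du,D^2u)+\dot\xi|Du|,\qquad u(0,\cdot)=u_0,
\]
has a unique bounded, uniformly continuous viscosity solution $u^\xi$.

A closed set $Z\subset[a,b]\times\R^{n+1}$ is a \emph{$\xi$-subflow} in $(a,b)\times O$ if $1_Z$ is a viscosity subsolution there. Equivalently,
\[
\partial_t\varphi\le F^*(D\varphi,D^2\varphi)+\dot\xi|D\varphi|
\]
at every local minimum of $\varphi|_Z$ in $(a,b)\times O$, for all test functions $\varphi$. This is a local property. Examples are the sets $\{u^\xi\ge\gamma\}$ and smooth domains whose defect is at most $\dot\xi$.

The comparison principle has the following form. Let $O$ be a ball or $\R^{n+1}$. If $u^\xi\ge\gamma$ on the part of a $\xi$-subflow in the parabolic boundary of $(a,b)\times O$, then $u^\xi\ge\gamma$ on the whole subflow in $[a,b)\times O$. For these facts see \cite{CGG,ES,GGIS,Gi}.

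For $\xi,\zeta\in C^1$, apply Lemma \ref{lem:gap}(1) and comparison to $Z=\{u^\zeta\ge\gamma\}$, with $L(0)>\|\xi-\zeta\|_\infty$. This gives $u^\xi\ge\gamma-\|Du_0\|_\infty L(0)$ on $Z$. Consequently
\begin{equation}\label{eq:stab}
\|u^\xi-u^\zeta\|_\infty\le\|Du_0\|_\infty\,\|\xi-\zeta\|_\infty
\end{equation}
on every bounded time interval. Thus $\xi\mapsto u^\xi$ extends to continuous paths, and \eqref{eq:stab} remains valid. This extension is the pathwise solution of Lions and Souganidis \cite{LS,Sou,SY}, and the solution to \eqref{eq:spde} is $u^{\ve\xi}$.

\end{document}
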